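\documentclass[11pt, leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=red]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\RP{\mathbb{RP}}
\def\S{\mathbb{S}}
\def\H{\mathcal{H}}
\def\M{\mathscr{M}}
\def\one{\mathbf{1}}
\def\dist{\operatorname{dist}}
\def\Lip{\operatorname{Lip}}
\def\Var{\operatorname{Var}}

\begin{document}

\title[Homothets of sets of finite perimeter]{A van Aardenne-Ehrenfest theorem for homothets of sets of finite perimeter}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
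We prove that irregularities of distribution under translations and dilations alone do not require convexity. That is, if $E \subset \R^d$, $d \ge 2$, is a bounded set of finite perimeter and positive volume, then the mean square discrepancy of a point set of density $N$ with respect to the homothets of $E$ tends to infinity with $N$, uniformly over all point sets. This covers every bounded Lipschitz domain and every rectifiable Jordan domain. For polyhedral sets, convex or not, the mean square is at least $c \log N$, which is Roth's order in the plane.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and the main theorem}
A basic principle of discrepancy theory is that a discrete set cannot imitate Lebesgue measure on all members of a sufficiently rich family of test sets. Its first instance is the theorem of van Aardenne-Ehrenfest \cite{AE}. In geometric form, it says that the discrepancy of $N$ points in the unit square with respect to axis-parallel rectangles tends to infinity with $N$. Roth \cite{Roth} showed that the mean square of this discrepancy is at least $c\log N$, and Schmidt \cite{Sch7} obtained the same lower bound for its supremum.

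It is natural to replace rectangles by the copies of an arbitrary shape $E$. When the copies may be rotated, the principle holds in great generality. Beck \cite{Be1} and Montgomery \cite{Mon} proved polynomial lower bounds for convex bodies and for piecewise smooth domains. Brandolini, Colzani and Travaglini \cite{BCT} extended such bounds to a large class of bounded sets, including sets with fractal boundary.

The problem is more delicate for \emph{homothets} $x+rE$, $r>0$, because a point set can then be adapted to the directions in which $\partial E$ faces. Beck \cite{Be2} proved that the homothetic discrepancy of every planar convex body is at least of order $(\log N)^{1/2}$. K\'{a}rolyi \cite{Kar} studied convex bodies in higher dimensions, and Drmota \cite{Drm} obtained Roth's order $(\log N)^{(d-1)/2}$ for convex polytopes. More recently, Brandolini and Travaglini \cite{BT} found sharp mean square bounds for several classes of planar convex bodies; see also \cite{Ber, BBM}.

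However, all these results on homothets assume convexity. As far as we know, even the unboundedness of the discrepancy has remained open for a general Lipschitz domain. The purpose of this paper is to prove it for every set of finite perimeter. The Fourier analytic proofs in the convex case rest on a lower bound for $|\widehat{\one_E}|$, averaged along a ray, in terms of the size of the corresponding caps of $E$. Without convexity, distant parts of the boundary can cancel along the rays where the spectrum of the point set lies. For example, consider
\[
f := \big(\one_{[0,1)}-\one_{[1,2)}\big) \otimes \big(\one_{[0,1)}-\one_{[1,2)}\big)
\quad\text{ and }\quad
P := n^{-1}\Z^2 .
\]
The function $f$ is a difference of indicators of two polygonal sets, with edges and corners like those of a square. Nevertheless, $\int f=0$ and $|\sum_{p \in P} f((p-x)/r)| \le 1$ for all $x$, $r$ and $n$. Thus a proof has to use some global information about $E$, and not only the local shape of its boundary.

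By a \emph{point set} we mean a locally finite subset of $\R^d$, where repetitions are allowed. Given a point set $P$ and a real number $N \ge 2$, its \emph{discrepancy function} is
\begin{equation}\label{def:D}
D(x,r) := \#\big(P \cap (x+rE)\big) - N r^d |E|, \qquad x \in \R^d, \ r>0.
\end{equation}
Our main result reads as follows.

\begin{theorem}\label{thm:main}
Let $d \ge 2$, and let $E \subset \R^d$ be a bounded set of finite perimeter (cf. Definition \ref{def:fp}) with $|E|>0$. Given an open ball $B \subset \R^d$ and $\rho>0$, put
\[
V(N) := \inf_{P} \int_0^{\rho} \int_B |D(x,r)|^2 \, dx \, dr,
\]
where the infimum is taken over all point sets. Then the following hold:
\begin{enumerate}
\item[(a)] $V(N) \to \infty$ as $N \to \infty$.
\item[(b)] If $E$ is polyhedral (cf. Definition \ref{def:fp}), then $V(N) \ge c \log N$ for all large $N$, where $c=c(E,B,\rho)>0$.
\end{enumerate}
\end{theorem}

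Since the statement is local, it applies in each of the usual settings.

\begin{corollary}\label{cor:main}
Let $E$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item[(a)] There is a function $\omega_E(N) \to \infty$ such that, for any $N$ points in $[0,1]^d$, some homothet $x+rE \subset [0,1]^d$ satisfies $|D(x,r)| \ge \omega_E(N)$.
\item[(b)] For every point set $P$ and every $\alpha>0$, the function $\#(P \cap (x+rE))-\alpha r^d|E|$ is unbounded on $\R^d \times (0,\infty)$.
\item[(c)] For every stationary point process $X$ on $\R^d$ of finite positive intensity, the number variance $\Var \#(X \cap rE)$ is an unbounded function of $r$.
\end{enumerate}
\end{corollary}

Theorem \ref{thm:main} is false for $d=1$, as an interval and an arithmetic progression show. The order in part (b) cannot be improved in general, since it is attained by the square (see \cite{BT}). We stress what is not proved here. Part (a) comes with no rate that is independent of $E$, and sets of infinite perimeter are not covered. For convex polytopes in dimension $d \ge 3$, the order in part (b) is weaker than the one in \cite{Drm}.

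The proof has three ingredients, and it uses no lower bound for $\widehat{\one_E}$. First, we attach to $E$ a vector measure on the space of hyperplanes, which we call its flux. It records the part of the boundary that is not cancelled by another part with the same tangent hyperplane, and it is nonzero because $E$ has positive volume. The flux is a relative of the Hadwiger invariants, which Grepstad and Lev \cite{GL} used to study bounded remainder polytopes. Second, we regard $D$ as a function of $d+1$ variables, and show that homogeneous Fourier multipliers on $\R^{d+1}$ separate the contributions of different tangent hyperplanes. The errors are small only in weak $L^1$. De Philippis and Rindler \cite{DR} used weak type bounds for multipliers in a similar way to control the polar of a singular measure. Finally, a translation of length comparable to $1/N$ changes each separated piece by an integer minus a multiple of its flux. Such a lower bound survives errors that are small in measure, whereas the separation itself is orthogonal in $L^2$. If the flux has no atoms, this yields arbitrarily many orthogonal pieces at once. If it has an atom, we obtain them from different scales. The latter argument is a finite form of a classical idea: a bounded remainder produces an eigenvalue, and there are only countably many eigenvalues (see \cite{FKS}, and \cite{Sch6} for a related countability theorem).

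\subsection{Sets of finite perimeter and their flux}\label{sec:def}
We now make these notions precise.

\begin{definition}\label{def:fp}
A bounded Borel set $E \subset \R^d$ has \emph{finite perimeter} if $\nabla \one_E$ is a finite vector measure. We then write
\[
\nabla \one_E = -\nu \, \sigma,
\]
where $\sigma := |\nabla \one_E|$ and $\nu$ is a Borel field of unit vectors, the outer normal. We call $E$ \emph{polyhedral} if it is a finite union of convex polytopes with nonempty interior.
\end{definition}

For $y \in \R^d$, set
\begin{equation}\label{def:w}
w(y) := \big(\nu(y), \, y \cdot \nu(y)\big) \in \R^{d+1}
\quad\text{ and }\quad
\omega(y) := \frac{w(y)}{|w(y)|} \in \S^d .
\end{equation}
We identify a hyperplane $\{z : z \cdot a = t\}$ with the point $[(a,t)]$ of the projective space $\RP^d$. Thus $[\omega(y)]$ is the unoriented tangent hyperplane of $E$ at $y$.

\begin{definition}\label{def:flux}
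For a Borel set $\Gamma \subset \RP^d$, let $g_\Gamma(y) := \one_\Gamma([\omega(y)])$. The \emph{flux} of $E$ is the $\R^d$-valued measure
\[
\Phi(\Gamma) := \int g_\Gamma \, \nu \, d\sigma .
\]
\end{definition}

\begin{definition}\label{def:M}
Let $\M$ consist of all functions $m(\zeta)=Q(\zeta)/|\zeta|^{2k}$ on $\R^{d+1} \setminus \{0\}$, where $k \ge 0$ and $Q$ is a real homogeneous polynomial of degree $2k$. We write $m(\partial)$ for the Fourier multiplier operator on $L^2(\R^{d+1})$ with symbol $m$.
\end{definition}

The class $\M$ is an algebra of continuous functions on $\RP^d$ which contains the constants and separates points. By the Stone--Weierstrass theorem, it is dense in $C(\RP^d)$.

The rest of the paper is arranged as follows. Section \ref{sec:pre} collects notation, two classical theorems, and some technical lemmas. In Section \ref{sec:red} we normalize the problem and deduce Corollary \ref{cor:main}. Section \ref{sec:aux} establishes the separation of tangent hyperplanes, and Section \ref{sec:main} contains the lower bounds.

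\section{Preliminaries}\label{sec:pre}

\subsection{Notation}\label{sec:notation}
\begin{itemize}
\item $B(x,t)$ is the open ball with center $x$ and radius $t$. The total variation of a measure $\lambda$ is $\|\lambda\|$. The norms $\|\cdot\|_{C^k}$ are taken on $B(0,1)$.

\item Points of $\R^{d+1}$ are written $(x,r)$, with $\partial_{d+1} := \partial_r$. The dual variable is $\zeta$. A vector $e \in \R^d$ is identified with $(e,0)$.

\item For $W \subset \R^{d+1}$, let $\|F\|_{1,\infty;W} := \sup_{t>0} t \, |\{z \in W : |F(z)|>t\}|$. This quantity is at most $\|F\|_{L^1(W)}$, and
\[
\|F_1+\dots+F_k\|_{1,\infty;W} \le k \sum_i \|F_i\|_{1,\infty;W}.
\]

\item We use the regions $U_0 \subset U_1 \subset U$, where
\[
U_0 := B(0,\tfrac12) \times (\tfrac12,\tfrac34), \quad
U_1 := B(0,\tfrac58) \times (\tfrac12,\tfrac78), \quad
U := B(0,1) \times (\tfrac14,1).
\]
Fix $\chi \in C_c^\infty(U)$ with $0 \le \chi \le 1$ and $\chi=1$ on $B(0,\frac78) \times (\frac38,\frac{15}{16})$.

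\item Given $N$, a unit vector $e \in \R^d$, a bounded function $\kappa$ on $\R$ with compact support, and $K>0$, we define
\begin{align*}
M_\kappa F(x,r) &:= \int_\R \kappa(Ns) F(x+se,r) \, ds, \\
\Delta_K F(x,r) &:= F(x+Ke/N,r)-F(x,r), \\
A_K F(x,r) &:= \frac NK \int_0^{K/N} F(x+se,r) \, ds .
\end{align*}
Note that $M_\kappa$ is convolution with a measure of total variation $\|\kappa\|_1/N$.

\item Let $\alpha_K := \one_{[0,K]}$ and $\beta_K(t) := (1-t/K)\one_{[0,K]}(t)$. Integration by parts gives
\begin{equation}\label{eq:ab}
M_{\alpha_K} \partial_e = \Delta_K
\quad\text{ and }\quad
M_{\beta_K} \partial_e = A_K-I .
\end{equation}

\item The constants implicit in $\lesssim$ and $\gtrsim$ depend only on $d$ and $E$, unless a subscript indicates otherwise.
\end{itemize}

\subsection{Two classical theorems}
The first statement combines De Giorgi's structure theorem and the slicing theorem for functions of bounded variation; see \cite[Theorems 3.59, 3.103 and 3.107]{AFP}.

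\begin{theorem}\label{thm:slice}
Let $E$ be a bounded set of finite perimeter. Then $\sigma$ is the restriction of the Hausdorff measure $\H^{d-1}$ to a Borel set $\partial^*E$. Moreover, for every unit vector $e$,
\[
\int \psi \, (e \cdot \nu) \, d\sigma = \int_{e^\perp} \int_\R \psi(z+te) \, d\sigma_z(t) \, dz
\]
for all bounded Borel functions $\psi$. Here, for almost every $z \in e^\perp$, the measure $\sigma_z$ is a finite sum of Dirac masses with signs $\pm1$, and $\int \|\sigma_z\| \, dz<\infty$.
\end{theorem}

The second is the Calder\'{o}n--Zygmund weak type estimate \cite[Chapters II and III]{Stein}. The version for measures follows from the one for $L^1$ functions by mollifying $\mu$.

\begin{theorem}\label{thm:CZ}
Let $S$ be smooth on $\R^{d+1} \setminus \{0\}$ and homogeneous of degree $0$. If $\mu$ is a finite measure and $G \in L^2(\R^{d+1})$ satisfies $\widehat G=S\widehat\mu$, then
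\[
\|G\|_{1,\infty;\R^{d+1}} \lesssim_S \|\mu\| .
\]
\end{theorem}

\subsection{Technical lemmas}

\begin{lemma}\label{lem:flux}
If $E$ is a bounded set of finite perimeter with $|E|>0$, then $\Phi \ne 0$.
\end{lemma}

\begin{proof}
For a hyperplane $H$, let $c(H)$ be its point closest to the origin. Then $c([\omega(y)])=(y \cdot \nu(y))\nu(y)$, which is bounded on the support of $\sigma$. The divergence theorem gives
\[
d\,|E| = \int y \cdot \nu \, d\sigma = \int c([\omega]) \cdot \nu \, d\sigma = \int c \cdot d\Phi . \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:alg}
For each $m \in \M$ there are finitely many polynomials $b_l$, indices $i_l,j_l$, and functions $T_l$, smooth on $\R^{d+1} \setminus \{0\}$ and homogeneous of degree $-1$, such that
\[
m(\zeta)-m(n) = \sum_l T_l(\zeta) \, b_l(n) \, \big(\zeta_{i_l} n_{j_l}-\zeta_{j_l} n_{i_l}\big)
\]
for all $\zeta \ne 0$ and $n \in \S^d$.
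\end{lemma}

\begin{proof}
If $m=Q/|\cdot|^{2k}$ and $|n|=1$, then
\[
|\zeta|^{2k}\big(m(\zeta)-m(n)\big) = Q(\zeta)|n|^{2k}-Q(n)|\zeta|^{2k} .
\]
The right-hand side is a linear combination of terms
\[
\prod_{q=1}^{2k} \zeta_{a_q} n_{b_q} - \prod_{q=1}^{2k} n_{a_q} \zeta_{b_q} .
\]
Exchange the factors one at a time. This writes each term as a sum of the differences $\zeta_{a_q}n_{b_q}-\zeta_{b_q}n_{a_q}$, multiplied by monomials of degree $2k-1$ in $\zeta$ and in $n$. It remains to divide by $|\zeta|^{2k}$.
\end{proof}

\begin{lemma}\label{lem:orth}
If $K_0>0$ and $K_j \ge 2K_{j-1}$ for $1 \le j \le J$, then for all $v \in L^2(\R^{d+1})$,
\[
\sum_{j=1}^J \|\Delta_{K_j} A_{K_{j-1}} v\|_2^2 \lesssim \|v\|_2^2 .
\]
\end{lemma}

\begin{proof}
Let $t := |\zeta \cdot e|/N$. The symbol of $\Delta_{K_j}A_{K_{j-1}}$ is bounded by a constant times $\min\{K_jt, \, 1, \, (K_{j-1}t)^{-1}\}$. The indices with $K_jt \le 1$ and those with $K_{j-1}t \ge 1$ contribute geometric series, and there is at most one other index. Plancherel's theorem completes the proof.
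\end{proof}

In the next lemma, we measure how well $\omega$ can be approximated by smooth maps. Set $\gamma := 1/(2d+4)$ and
\begin{equation}\label{def:theta}
\theta(N) := \inf \bigg\{\int |n-\omega| \, d\sigma + \|n\|_{C^2}^2 \, N^{-\gamma} : \ n \in C^\infty(\R^d;\S^d)\bigg\}.
\end{equation}

\begin{lemma}\label{lem:theta}
Let $E$ have finite perimeter and $\overline E \subset B(0,1)$. Then $\theta(N) \to 0$ as $N \to \infty$. If $E$ is polyhedral, then $\theta(N) \lesssim N^{-\gamma/5}$.
\end{lemma}

\begin{proof}
Let $\Pi: \R^d \to \S^d$ be the inverse stereographic projection from the pole $(0,\dots,0,1)$. It is smooth and has bounded derivatives. Since $|y \cdot \nu| \le 1$ on the support of $\sigma$, the map $\omega$ stays away from the pole there. Hence $\omega=\Pi \circ v$ for a bounded Borel map $v$. Approximating $v$ in $L^1(\sigma)$ by smooth maps gives the first assertion.

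Now let $E$ be polyhedral. Up to a null set, $\partial^*E$ is a finite union of $(d-1)$-dimensional convex polytopes, which we call facets. They can be chosen so that $v$ is constant on each of them and any two meet in dimension at most $d-2$. Extend $v$ to $\R^d$ by its value on the nearest facet, breaking ties in a fixed order. Mollify at scale $\delta$ to obtain $v_\delta$, and let $n := \Pi \circ v_\delta$. Then $\|n\|_{C^2} \lesssim \delta^{-2}$. Moreover, $n=\omega$ at each point of a facet whose distance to the other facets exceeds $2\delta$, and the remaining points have $\sigma$-measure $\lesssim \delta$. Thus $\theta(N) \lesssim \delta+\delta^{-4}N^{-\gamma}$, and we take $\delta=N^{-\gamma/5}$.
\end{proof}

\section{Reductions of the proof}\label{sec:red}

We first normalize the data. Let $x_1$ be the center of $B$, let $y_0 \in \R^d$, and let $a,b>0$. Put $E' := a(E-y_0)$. The map $p \mapsto (p-x_1)/b$ sends $x+rE$ to $x'+r'E'$, where
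\[
r=abr' \quad\text{ and }\quad x=x_1+bx'-ry_0,
\]
and it replaces $N$ by $b^dN$. Choose $a$ so small that $\overline{E'} \subset B(0,1)$. Then choose $b$ so small that $(x',r') \in B(0,4) \times (0,1)$ implies $(x,r) \in B \times (0,\rho)$. The Jacobian of this change of variables is constant. Hence we may assume that
\begin{equation}\label{eq:norm}
\overline E \subset B(0,1), \qquad B=B(0,4), \qquad \rho=1 .
\end{equation}
The flux moves with $E$ under translations and dilations. Choosing $y_0$ suitably, we may therefore also assume that
\begin{equation}\label{eq:atom0}
\text{if $\Phi$ has an atom, then it has one at a hyperplane through the origin.}
\end{equation}

Fix a point set $P$, and write
\[
\mathcal{A} := \int_0^1 \int_{B(0,4)} |D(x,r)|^2 \, dx \, dr .
\]
If $\mathcal{A}>\log N$, there is nothing to prove. So, in Sections \ref{sec:aux} and \ref{sec:main}, we always assume that $N$ is large and that
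\begin{equation}\label{eq:A}
\mathcal{A} \le \log N .
\end{equation}
To prove part (a), it suffices to find for every $J \ge 1$ a number $N_J$, independent of $P$, such that
\begin{equation}\label{red:a}
\mathcal{A} \gtrsim J \quad\text{ whenever } N \ge N_J .
\end{equation}
For part (b), we have to show that
\begin{equation}\label{red:b}
\mathcal{A} \gtrsim \log N \quad\text{ if $E$ is polyhedral.}
\end{equation}

Assuming these estimates for the moment, let us deduce Corollary \ref{cor:main}. For part (a), choose $B$ and $\rho$ so that $x+rE \subset [0,1]^d$ for all $x \in B$ and $0<r<\rho$. For part (b), apply Theorem \ref{thm:main} to $R^{-1}P$ with $N=\alpha R^d$ and $\rho=1$, and let $R \to \infty$. For part (c), let $\alpha$ be the intensity of $X$, apply the same argument to $R^{-1}X$, and take expectations. By stationarity,
\[
|B| \int_0^1 \Var \#(X \cap RrE) \, dr \ge V(\alpha R^d) \to \infty
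\quad\text{ as } R \to \infty .
\]

\section{Auxiliary results}\label{sec:aux}

We need discrepancy functions for more general test objects. For $\varphi \in L^1(\R^d)$ supported in $B(0,2)$, let
\[
D_\varphi(x,r) := \sum_{p \in P} \varphi\Big(\frac{p-x}{r}\Big) - Nr^d \int \varphi, \qquad (x,r) \in U,
\]
so that $D=D_{\one_E}$. More generally, for a finite measure $\lambda$ supported in $B(0,2)$, let $D_\lambda$ be the measure on $U$ given by
\[
\int \Psi \, dD_\lambda := \int r^d \bigg[\sum_{p \in P} \int \Psi(p-ry,r) \, d\lambda(y) - N\lambda(\R^d) \int \Psi(x,r) \, dx \bigg] dr
\]
for $\Psi \in C_c(U)$. The two definitions agree when $\lambda=\varphi \, dy$, and only points $p \in B(0,3)$ contribute.

Let $L_i := \partial/\partial y_i$ for $1 \le i \le d$, and let $L_{d+1} := y \cdot \nabla_y$. Then
\begin{equation}\label{eq:der}
\partial_i D_\varphi = -r^{-1} D_{L_i\varphi}, \qquad 1 \le i \le d+1 .
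\end{equation}
For smooth $\varphi$, this follows from the chain rule, since $\int L_i\varphi=0$ for $i \le d$ and $\int L_{d+1}\varphi=-d\int \varphi$. By mollification, it holds in the sense of distributions whenever $\varphi$ has bounded variation. In view of \eqref{def:w}, for smooth $\psi$ we have
\begin{equation}\label{eq:leib}
L_i(\psi \one_E) = (L_i\psi)\one_E - \psi \, w_i \, \sigma .
\end{equation}

\subsection{Equidistribution}

\begin{lemma}\label{lem:equi}
The following statements hold:
\begin{enumerate}
\item[(a)] One has $\#(P \cap B(0,3)) \lesssim N$. Consequently, $\|D_\lambda\| \lesssim N\|\lambda\|$.
\item[(b)] For every $\psi \in C^1(\R^d)$, one has $\|D_{\psi\one_E}\|_{L^1(U)} \lesssim \|\psi\|_{C^1} N^{1-\gamma}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $p \in B(0,3)$ and $r<1$, then $p-rE \subset B(0,4)$. Hence
\[
r^d|E| \, \#(P \cap B(0,3)) \le \int_{B(0,4)} \big(Nr^d|E|+|D(x,r)|\big) \, dx .
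\]
Integrating over $r \in (\frac12,1)$ and using \eqref{eq:A}, we obtain part (a).

To show part (b), we first claim that every Lipschitz function $\phi$ supported in $B(0,\frac52)$ satisfies
\begin{equation}\label{eq:lip}
\bigg|\sum_{p \in P} \phi(p)-N\int \phi\bigg| \lesssim \Lip(\phi) \, N^{1-2\gamma} .
\end{equation}
Let $\delta := N^{-2\gamma}=N^{-1/(d+2)}$, and choose $r \in (\delta/2,\delta)$ with $\int_{B(0,4)} |D(x,r)|^2 dx \le 2\mathcal{A}/\delta$. The function $\phi_r(p) := |E|^{-1}\int_E \phi(p-ry) \, dy$ is supported in $B(0,3)$. It satisfies $|\phi_r-\phi| \le \delta\Lip(\phi)$ and
\[
\sum_{p \in P} \phi_r(p)-N\int \phi = \frac{1}{r^d|E|} \int \phi(x) D(x,r) \, dx .
\]
By part (a), the left-hand side of \eqref{eq:lip} is therefore $\lesssim \Lip(\phi)(N\delta+\delta^{-d-1/2}\mathcal{A}^{1/2})$. Together with \eqref{eq:A}, this gives \eqref{eq:lip}.

Now let $\varphi$ be the mollification of $\psi\one_E$ at scale $N^{-\gamma}$. Since $E$ has finite perimeter,
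\[
\|\varphi-\psi\one_E\|_1 \lesssim \|\psi\|_{C^1}N^{-\gamma}
\quad\text{ and }\quad
\Lip(\varphi) \lesssim \|\psi\|_{C^1}N^{\gamma} .
\]
Apply part (a) to $\varphi-\psi\one_E$, and apply \eqref{eq:lip} to $\phi=\varphi((\cdot-x)/r)$ for each $(x,r) \in U$. This yields part (b).
\end{proof}

\subsection{Counting crossings}
Fix a unit vector $e$, and let $\pi$ be the orthogonal projection onto $e^\perp$. In this subsection and the next, $\kappa$ is one of the functions $\alpha_K$ and $\beta_K$, where $0<K \le N/8$. For a bounded Borel function $g$, define
\[
Z_\kappa[g] := r^{-1} M_\kappa D_{g \, (e \cdot \nu)\sigma} \quad\text{ on } U_1 .
\]
When $\kappa=\alpha_K$, this counts, with signs and with weight $g$, the points that cross the boundary of $x+rE$ while $x$ moves to $x+Ke/N$, and it subtracts the mean.

\begin{lemma}\label{lem:Z}
The measure $Z_\kappa[g]$ is an integrable function on $U_1$, and the following hold:
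\begin{enumerate}
\item[(a)] $\|Z_\kappa[g]\|_{L^1(U_1)} \lesssim K\|g\|_{L^1(\sigma)}$.
\item[(b)] For every Borel set $\Gamma \subset \RP^d$,
\[
Z_{\alpha_K}[g_\Gamma](x,r) + Kr^{d-1} \, e \cdot \Phi(\Gamma) \in \Z \quad\text{ for a.e. } (x,r) \in U_1 .
\]
\item[(c)] If $\Gamma$ consists of the single hyperplane $e^\perp$, then there is a Borel function $a: e^\perp \to \{0,\pm1\}$, supported in $B(0,1)$, such that $\Phi(\Gamma)=(\int a)\,e$ and
\[
Z_\kappa[g_\Gamma](x,r) = \sum_{p \in P} a\Big(\frac{\pi(p-x)}{r}\Big) \, \kappa\big(N(p-x) \cdot e\big) - r^{d-1} \int a \int \kappa .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $z_p := \pi(p-x)/r$. If $\varphi \in L^1$, the substitution $s=(p-x) \cdot e-rt$ gives
\[
\frac1r \int \kappa(Ns) \, \varphi\Big(\frac{p-x-se}{r}\Big) ds
= \int \kappa\big(N((p-x) \cdot e-rt)\big) \, \varphi(z_p+te) \, dt .
\]
The same computation applies to the measure $g \, (e \cdot \nu)\sigma$, by Theorem \ref{thm:slice} and Fubini's theorem. It shows that $Z_\kappa[g]$ is the function
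\begin{equation}\label{eq:Z}
\sum_{p \in P} \int \kappa\big(N((p-x) \cdot e-rt)\big) \, g(z_p+te) \, d\sigma_{z_p}(t)
- r^{d-1} \int g \, (e \cdot \nu) \, d\sigma \int \kappa .
\end{equation}
Part (a) follows from Lemma \ref{lem:equi} part (a), because $M_\kappa$ has total variation at most $K/N$. If $g$ and $\kappa$ take only the values $0$ and $1$, then the sum in \eqref{eq:Z} is an integer. This proves part (b).

In the situation of part (c), $g_\Gamma(y)=1$ means that $y \in e^\perp$ and $\nu(y)=\pm e$. By Theorem \ref{thm:slice}, $g_\Gamma \, \nu \, \sigma$ is therefore $a \, e$ times Lebesgue measure on $e^\perp$, with $a$ as stated. Substituting this into \eqref{eq:Z} completes the proof.
\end{proof}

\subsection{Separation of tangent hyperplanes}
Set $u := \chi D$, extended by zero to $\R^{d+1}$. Note that
\begin{equation}\label{eq:u}
\|u\|_2^2 \le \mathcal{A} .
\end{equation}
The next proposition is the core of the proof. It says that, at scale $1/N$, the multiplier $m(\partial)$ acts on $u$ by giving the weight $m(\omega(y))$ to the boundary point $y$.

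\begin{proposition}\label{pro:sep}
For every $m \in \M$ there is a constant $C_m$, independent of $P$, $N$ and $K$, such that for all Borel sets $\Gamma \subset \RP^d$,
\[
\big\|M_\kappa \partial_e \, m(\partial)u - Z_\kappa[g_\Gamma]\big\|_{1,\infty;U_1}
\lesssim K\Big(\|m(\omega)-g_\Gamma\|_{L^1(\sigma)} + C_m \, \theta(N)\Big).
\]
\end{proposition}

\begin{proof}
Let $n \in C^\infty(\R^d;\S^d)$, and write
\[
\mathscr{E} := \int |n-\omega| \, d\sigma + \|n\|_{C^2}^2 \, N^{-\gamma} .
\]
By Lemma \ref{lem:Z} part (a) and \eqref{def:theta}, it suffices to prove that
\begin{equation}\label{eq:sep}
\big\|M_\kappa \partial_e \, m(\partial)u - Z_\kappa[m(\omega)]\big\|_{1,\infty;U_1} \lesssim_m K\mathscr{E} .
\end{equation}
For a smooth function $\psi$ on $\R^d$, let $u_\psi := \chi D_{\psi\one_E}$. This is a bounded function with compact support, it depends linearly on $\psi$, and $u_1=u$.

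First, we compare $m(\partial)u$ with $u_{m(n)}$. For fixed $\zeta \ne 0$, Lemma \ref{lem:alg} with $n=n(y)$ is an identity between smooth functions of $y$. Apply the linear functional $\psi \mapsto \widehat{u_\psi}(\zeta)$ to it. This gives
\begin{equation}\label{eq:four}
m(\zeta)\widehat u(\zeta)-\widehat{u_{m(n)}}(\zeta) = \frac{1}{2\pi \mathrm{i}} \sum_l T_l(\zeta) \, \widehat{\mu_l}(\zeta),
\end{equation}
where, with $b=b_l(n)$, $i=i_l$ and $j=j_l$,
\[
\mu_l := \partial_i u_{bn_j}-\partial_j u_{bn_i} .
\]
By \eqref{eq:der} and \eqref{eq:leib},
\begin{align*}
\mu_l &= (\partial_i\chi) D_{bn_j\one_E}-(\partial_j\chi) D_{bn_i\one_E}
- \frac{\chi}{r} \, D_{(L_i(bn_j)-L_j(bn_i))\one_E} \\
&\qquad + \frac{\chi}{r} \, D_{b \, (n_jw_i-n_iw_j)\sigma} .
\end{align*}
Lemma \ref{lem:equi} part (b) bounds the $L^1$ norms of the first three terms by a multiple of $\|n\|_{C^2}^2N^{1-\gamma}$. In the last term, we have
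\[
|n_jw_i-n_iw_j| = |w| \, |(n_j-\omega_j)\omega_i-(n_i-\omega_i)\omega_j| \le 4|n-\omega|
\]
on the support of $\sigma$. Hence Lemma \ref{lem:equi} part (a) yields $\|\mu_l\| \lesssim_m N\mathscr{E}$, and so
\begin{equation}\label{eq:mu}
\|M_\kappa \mu_l\| \lesssim_m K\mathscr{E} .
\end{equation}

Now multiply \eqref{eq:four} by the symbol of $M_\kappa\partial_e$. We obtain
\[
M_\kappa\partial_e\big(m(\partial)u-u_{m(n)}\big) = \sum_l G_l,
\quad\text{ where }\quad
\widehat{G_l}(\zeta) := (\zeta \cdot e) \, T_l(\zeta) \, \widehat{M_\kappa\mu_l}(\zeta) .
\]
Each $G_l$ belongs to $L^2$. Indeed, the symbol of $M_\kappa\partial_e$ is bounded by \eqref{eq:ab}, the functions $\zeta_iT_l(\zeta)$ and $\zeta_jT_l(\zeta)$ are bounded, and $u_{bn_i},u_{bn_j} \in L^2$. Since $(\zeta \cdot e)T_l(\zeta)$ is homogeneous of degree $0$, Theorem \ref{thm:CZ} and \eqref{eq:mu} imply
\begin{equation}\label{eq:sep1}
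\big\|M_\kappa\partial_e\big(m(\partial)u-u_{m(n)}\big)\big\|_{1,\infty;U_1} \lesssim_m K\mathscr{E} .
\end{equation}

Second, we compute $M_\kappa\partial_e u_{m(n)}$. As $K/N \le 1/8$, its values on $U_1$ involve only points where $\chi=1$. Thus \eqref{eq:der} and \eqref{eq:leib} give, on $U_1$,
\[
M_\kappa\partial_e u_{m(n)} = Z_\kappa[m(n)]-r^{-1}M_\kappa D_{(\partial_e m(n))\one_E} .
\]
By Lemma \ref{lem:equi} part (b), the last term has norm $\lesssim_m K\|n\|_{C^2}^2N^{-\gamma}$ in $L^1(U_1)$. By Lemma \ref{lem:Z} part (a) and the Lipschitz continuity of $m$ on $\S^d$,
\[
\|Z_\kappa[m(n)]-Z_\kappa[m(\omega)]\|_{L^1(U_1)} \lesssim_m K\int |n-\omega| \, d\sigma .
\]
These two estimates and \eqref{eq:sep1} prove \eqref{eq:sep}.
\end{proof}

\section{The main estimates}\label{sec:main}

We are now ready to prove \eqref{red:a} and \eqref{red:b}. Put $\varepsilon_0 := 2^{-d-2}|U_0|$. We will use the following consequence of the definition of the weak norm:
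\begin{equation}\label{eq:obs}
|Z| \ge 2^{-d} \text{ a.e. on } U_0 \ \text{ and } \ \|F-Z\|_{1,\infty;U_0} \le \varepsilon_0
\quad\Longrightarrow\quad \|F\|_2^2 \gtrsim 1 .
\end{equation}
Indeed, under these hypotheses, $|F| \ge 2^{-d-1}$ on at least half of $U_0$.

\subsection{$\Phi$ has no atoms}
By Lemma \ref{lem:flux}, there is a unit vector $e$ such that the signed measure $e \cdot \Phi$ is nonzero. It has no atoms. Given $J$, the Hahn decomposition and inner regularity provide disjoint compact sets $\Gamma_1,\dots,\Gamma_J \subset \RP^d$ with $e \cdot \Phi(\Gamma_j) \ne 0$. Let
\[
K_j := \frac{1}{2 \, |e \cdot \Phi(\Gamma_j)|} .
\]
For $N \ge 8\max_j K_j$, Lemma \ref{lem:Z} part (b) shows that $Z_{\alpha_{K_j}}[g_{\Gamma_j}]$ differs from an integer by $\pm r^{d-1}/2$. Therefore,
\begin{equation}\label{eq:low1}
\big|Z_{\alpha_{K_j}}[g_{\Gamma_j}]\big| \ge 2^{-d} \quad\text{ a.e. on } U_0 .
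\end{equation}

Fix a metric on $\RP^d$. For large $k$, the continuous functions $(1-k\dist(\cdot,\Gamma_j))_+$ have disjoint supports, and they converge pointwise to $\one_{\Gamma_j}$ as $k \to \infty$. Approximating them uniformly, we find for any $\varepsilon>0$ multipliers $m_j \in \M$ such that
\[
\sum_{j=1}^J m_j^2 \le 2
\quad\text{ and }\quad
K_j\|m_j(\omega)-g_{\Gamma_j}\|_{L^1(\sigma)} \le \varepsilon .
\]
None of these choices depends on $P$ or $N$. Take $\varepsilon$ small, and then $N$ large. Proposition \ref{pro:sep}, Lemma \ref{lem:theta} and \eqref{eq:ab} give
\[
\big\|\Delta_{K_j}m_j(\partial)u-Z_{\alpha_{K_j}}[g_{\Gamma_j}]\big\|_{1,\infty;U_0} \le \varepsilon_0, \qquad 1 \le j \le J .
\]
It follows from \eqref{eq:obs}, \eqref{eq:low1}, Plancherel's theorem and \eqref{eq:u} that
\[
J \lesssim \sum_{j=1}^J \|\Delta_{K_j}m_j(\partial)u\|_2^2
\le 4\sum_{j=1}^J \|m_j(\partial)u\|_2^2 \le 8\mathcal{A} .
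\]
This proves \eqref{red:a} in the present case.

\subsection{$\Phi$ has an atom}\label{sec:atom}
By \eqref{eq:atom0}, there is a unit vector $e$ such that $\Phi(\Gamma) \ne 0$, where $\Gamma$ consists of the hyperplane $e^\perp$. Let $a$ be as in Lemma \ref{lem:Z} part (c), so that $a_0 := \int a \ne 0$. For $0<s \le 1/8$, write
\[
\delta_sF(x,r) := F(x,r+s)-F(x,r)
\]
and
\[
\eta(s) := s+\sup_{1/2 \le r \le 3/4} \Big\|a\Big(\frac{\cdot}{r+s}\Big)-a\Big(\frac{\cdot}{r}\Big)\Big\|_{L^1(e^\perp)} .
\]
Since dilations act continuously on $L^1(e^\perp)$, we have $\eta(s) \to 0$ as $s \to 0$. For $K>0$, set
\[
s(K) := \frac{1}{2(d-1)|a_0|K} .
\]

\begin{lemma}\label{lem:chain}
There is $\varepsilon>0$, depending only on $d$ and $E$, with the following property. Let $m \in \M$, and let $1=K_0<K_1<\dots<K_J \le N/8$ satisfy
\begin{equation}\label{eq:hyp1}
K_j \ge 2K_{j-1}, \qquad s(K_j) \le \tfrac18, \qquad K_{j-1} \, \eta(s(K_j)) \le \varepsilon
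\end{equation}
for $1 \le j \le J$, as well as
\begin{equation}\label{eq:hyp2}
K_J\Big(\|m(\omega)-g_\Gamma\|_{L^1(\sigma)}+C_m \, \theta(N)\Big) \le \varepsilon .
\end{equation}
Then $J \lesssim \|m\|_\infty^2 \, \mathcal{A}$.
\end{lemma}

\begin{proof}
Let $v := m(\partial)u$. Fix $j$, and abbreviate $K := K_j$, $K' := K_{j-1}$ and $s := s(K_j)$. We split
\begin{equation}\label{eq:split}
\delta_s\Delta_KA_{K'}v = \delta_s\Delta_Kv+\Delta_K\delta_s(A_{K'}-I)v .
\end{equation}
When $(x,r) \in U_0$, all the shifts in $\Delta_K$ and $\delta_s$ stay inside $U_1$.

Consider the first term. By \eqref{eq:ab}, Proposition \ref{pro:sep} and \eqref{eq:hyp2},
\begin{equation}\label{eq:t1}
\big\|\delta_s\Delta_Kv-\delta_sZ_{\alpha_K}[g_\Gamma]\big\|_{1,\infty;U_0} \lesssim \varepsilon .
\end{equation}
By Lemma \ref{lem:Z} part (b), $\delta_sZ_{\alpha_K}[g_\Gamma]$ differs from an integer by
\[
\pm Ka_0\big((r+s)^{d-1}-r^{d-1}\big) = \pm\tfrac12\vartheta^{d-2}
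\]
for some $\vartheta \in (r,r+s) \subset (\frac12,1)$. This is the only place where we need $d \ge 2$. Consequently,
\begin{equation}\label{eq:low2}
\big|\delta_sZ_{\alpha_K}[g_\Gamma]\big| \ge 2^{-d} \quad\text{ a.e. on } U_0 .
\end{equation}

We turn to the second term in \eqref{eq:split}. Let $W := B(0,\frac58) \times (\frac12,\frac34)$. For each $p \in P$ and $r \in (\frac12,\frac34)$,
\[
\int_{\R^d} \Big|a\Big(\frac{\pi(p-x)}{r+s}\Big)-a\Big(\frac{\pi(p-x)}{r}\Big)\Big| \, \beta_{K'}\big(N(p-x) \cdot e\big) \, dx
\le \frac{K'\eta(s)}{N} .
\]
Only points of $B(0,3)$ contribute on $W$, and there are $\lesssim N$ of them. Hence Lemma \ref{lem:Z} part (c) and \eqref{eq:hyp1} give
\[
\big\|\delta_sZ_{\beta_{K'}}[g_\Gamma]\big\|_{L^1(W)} \lesssim K'\eta(s) \le \varepsilon .
\]
By \eqref{eq:ab}, Proposition \ref{pro:sep} and \eqref{eq:hyp2}, it follows that $\|\delta_s(A_{K'}-I)v\|_{1,\infty;W} \lesssim \varepsilon$. Therefore,
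\begin{equation}\label{eq:t2}
\big\|\Delta_K\delta_s(A_{K'}-I)v\big\|_{1,\infty;U_0} \lesssim \varepsilon .
\end{equation}

If $\varepsilon$ is small enough, then \eqref{eq:split}, \eqref{eq:t1} and \eqref{eq:t2} yield
\[
\big\|\delta_s\Delta_KA_{K'}v-\delta_sZ_{\alpha_K}[g_\Gamma]\big\|_{1,\infty;U_0} \le \varepsilon_0 .
\]
In light of \eqref{eq:obs} and \eqref{eq:low2}, we conclude that
\[
1 \lesssim \|\delta_s\Delta_KA_{K'}v\|_2^2 \le 4\|\Delta_{K_j}A_{K_{j-1}}v\|_2^2 .
\]
Summing over $j$, and using Lemma \ref{lem:orth} and \eqref{eq:u}, we obtain $J \lesssim \|v\|_2^2 \le \|m\|_\infty^2\mathcal{A}$.
\end{proof}

Now let $J$ be given. Since $\eta(s(K)) \to 0$ as $K \to \infty$, we can choose $K_1,\dots,K_J$ successively so that \eqref{eq:hyp1} holds. Next, let
\[
m(\zeta) := \frac{(\zeta \cdot e)^{2k}}{|\zeta|^{2k}} .
\]
Then $\|m\|_\infty=1$, and $m \to \one_\Gamma$ pointwise on $\RP^d$ as $k \to \infty$. Choose $k$ so that $K_J\|m(\omega)-g_\Gamma\|_{L^1(\sigma)} \le \varepsilon/2$. By Lemma \ref{lem:theta}, \eqref{eq:hyp2} then holds for all $N \ge N_J$, where $N_J$ does not depend on $P$. Lemma \ref{lem:chain} gives \eqref{red:a}. Together with the previous case, this proves Theorem \ref{thm:compact-a} part (a).

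\subsection{$E$ is polyhedral}
In this case there are only finitely many tangent hyperplanes. By Lemma \ref{lem:flux}, $\Phi$ has an atom, so we may use the notation of Section \ref{sec:atom}. Let $\omega_0 := (e,0)$, and let $[\omega_1],\dots,[\omega_q]$ be the tangent hyperplanes other than $[\omega_0]$, where $|\omega_i|=1$. Define
\[
m(\zeta) := \prod_{i=1}^q \frac{1-(\zeta \cdot \omega_i)^2/|\zeta|^2}{1-(\omega_0 \cdot \omega_i)^2} .
\]
This multiplier belongs to $\M$ and depends only on $E$. It satisfies $m(\omega)=g_\Gamma$ almost everywhere with respect to $\sigma$.

The function $a$ is a finite linear combination of indicators of convex polytopes in $e^\perp$. Hence $\eta(s) \lesssim s$, and \eqref{eq:hyp1} holds for $K_j := \Lambda^j$ if $\Lambda=\Lambda(E)$ is large enough. By Lemma \ref{lem:theta}, we have $\theta(N) \lesssim N^{-\gamma/5}$. Therefore, if $N$ is large and
\[
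J := \Big\lfloor \frac{\gamma \log N}{10 \log \Lambda} \Big\rfloor,
\]
then $K_J \le N^{\gamma/10} \le N/8$ and \eqref{eq:hyp2} holds. Lemma \ref{lem:chain} now gives $\mathcal{A} \gtrsim J \gtrsim \log N$. This is \eqref{red:b}, and the proof of Theorem \ref{thm:main} is complete.

\end{document}
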